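\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\RD}{\mathrm{RD}}
\DeclareMathOperator{\supp}{supp}

\title[Davies' conjecture for coverings]
{On Davies' Strong Ratio Limit Conjecture for Coverings of Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Heat kernel, ratio limit theorem, positive solutions, conformal measure, rapid decay, three-manifold.}

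\begin{document}

\begin{abstract}
We prove Davies' conjecture for the heat kernel $k$ of a periodic Schr\"odinger operator on a normal covering of a closed manifold, under the single assumption $\int_1^\infty t\,\mathrm{e}^{\lambda_0t}k(x,x,t)\dd t=\infty$. We deduce that the conjecture holds, for every Riemannian metric, on the universal covering of each closed aspherical manifold of dimension at most three, and of each closed manifold with a hyperbolic fundamental group. The criterion also applies to symmetric random walks on arbitrary countable groups, and there it is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

Let $P=-\Delta+V$ be a Schr\"odinger operator with a smooth bounded potential on a complete connected Riemannian manifold $M$. We write $k(x,y,t)$ for its heat kernel, $\lambda_0$ for the bottom of its spectrum, and $\mathcal{C}_P(M)$ for the cone of positive solutions of $Pu=0$. The operator $P-\lambda_0$ is called \emph{critical} if
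\begin{equation}\label{eqcrit}
\int_1^\infty \mathrm{e}^{\lambda_0t}k(x,x,t)\dd t=\infty,
\end{equation}
and \emph{subcritical} otherwise. The exponential rate of decay of $k$ is $\lambda_0$ at every pair of points \cite[Remark~4]{FKP}. E.~B.~Davies \cite{D} conjectured that the entire large time behavior of $k$ is the same at all pairs of points, up to a constant factor.

\begin{conjecture}[Davies]\label{conjD}
For fixed $x_0,y_0\in M$, the limit
\begin{equation}\label{eqD}
a(x,y)=\lim_{t\to\infty}\frac{k(x,y,t)}{k(x_0,y_0,t)}
\end{equation}
exists for all $x,y\in M$, and $a(\cdot,y)$ and $a(x,\cdot)$ belong to $\mathcal{C}_{P-\lambda_0}(M)$.
\end{conjecture}

This statement underlies the comparison of critical and subcritical heat kernels by Fraas, Krej\v{c}i\v{r}\'{\i}k and Pinchover \cite{FKP}; see also \cite{P06}. It is true when $\dim\mathcal{C}_{P-\lambda_0}(M)=1$, and hence under \eqref{eqcrit} \cite[Corollary~2.7]{ABJ}. Some hypothesis is needed, as shown by Kozma \cite{K} for graphs and by Li \cite{Li} for surfaces of bounded curvature. In both examples the geometry is altered at infinitely many scales.

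Our subject is the \emph{periodic} case, in which $M$ is a normal covering of a closed manifold, with deck group $\Gamma$, and $V$ is $\Gamma$-invariant. Here \eqref{eqcrit} is of little use, since it never holds for a nonamenable $\Gamma$. The main known result is due to Ledrappier and Lim \cite{LL}. On the universal covering of a closed manifold of negative curvature, with $V=0$, they proved that $k(x,y,t)\sim c(x,y)t^{-3/2}\mathrm{e}^{-\lambda_0t}$, which implies \eqref{eqD}. Their proof depends on negative curvature through Ancona's inequalities and the mixing of the geodesic flow.

We show that periodicity alone gains a full power of $t$ in \eqref{eqcrit}. Call $P$ \emph{divergent} in $M$ if
\begin{equation}\label{eqdiv}
\int_1^\infty t\,\mathrm{e}^{\lambda_0t}k(x,x,t)\dd t=\infty .
\end{equation}
Our results are as follows.
\begin{enumerate}
\item Davies' conjecture holds for every divergent periodic operator. Nothing is assumed about $\Gamma$ or about the curvature (Theorem~\ref{thmmain}).
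\item If $\Gamma$ has rapid decay of degree two, then \emph{every} periodic operator is divergent (Theorem~\ref{thmRD}). This applies to hyperbolic groups and to many relatively hyperbolic groups (Corollary~\ref{correl}).
\item Davies' conjecture holds on the universal covering of every closed Riemannian manifold of dimension at most three, with the possible exception of manifolds whose orientable cover is a connected sum with a Sol summand. In particular, it holds for all aspherical ones (Theorem~\ref{thm3}).
\item The analogue of (1) holds for symmetric random walks on any countable group. In that setting the weight $t$ in \eqref{eqdiv} cannot be replaced by any weight of faster growth (Theorems~\ref{thmwalk} and~\ref{thmsharp}).
\end{enumerate}
We obtain the ratio limit without determining the asymptotics of $k$.

\begin{remark}
For symmetric random walks, the strong ratio limit property is known on amenable groups \cite{Av}. For finitely supported ones it is also known on hyperbolic groups \cite{Go}, and for large classes of walks on relatively hyperbolic groups \cite{Du,DG,DDG}. In these nonamenable cases it is deduced from a local limit theorem. The general question is raised in \cite{DDG,DGP}. The word \emph{divergent} is borrowed from the literature on relatively hyperbolic groups.
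\end{remark}

\begin{remark}
The proof of (1) shows that the limit points of \eqref{eqD} come from conformal measures on the space of positive solutions, and that such a measure is unique under \eqref{eqdiv}. In negative curvature this measure was constructed in \cite{LL}. The uniqueness statement is modelled on that of Sullivan \cite{Su} for Kleinian groups of divergence type. In place of the shadow lemma we adapt the second moment estimate of Lyons, Peres and Schramm \cite{LPS} for intersections of transitive Markov chains.

That rapid decay gives lower bounds for heat kernels was observed in \cite{CPS}. The groups in (2) and (3) are known to have rapid decay of \emph{some} degree (see \cite{DS,Ch}), and degree $3/2$ is known for hyperbolic groups (see \cite{Ni,Ch}). We need degree two, and obtain it by refining the counting arguments of Dru\c{t}u and Sapir \cite{DS,Sa}.
\end{remark}

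Section~\ref{secprel} reduces Conjecture~\ref{conjD} to the uniqueness of a conformal measure, and Section~\ref{secdiv} proves this uniqueness in the divergent case. Rapid decay is treated in Section~\ref{secRD} and three-manifolds in Section~\ref{sec3}. Section~\ref{secwalk} deals with random walks and ends with an open question.

\section{Preliminaries}\label{secprel}

In Sections~\ref{secprel}--\ref{sec3}, the group $\Gamma$ acts on $M$ by isometries, freely, properly and cocompactly, and $V$ is smooth and $\Gamma$-invariant. This setting covers all symmetric second-order elliptic operators with smooth real invariant coefficients, by a change of the metric and a conjugation by a positive invariant function. Subtracting a constant from $V$, \emph{we assume that $\lambda_0=0$}.

Fix a relatively compact fundamental domain $\F$, and put $(\gamma f)(x)=f(\gamma^{-1}x)$. The letters $c,C$ denote positive constants, and $f\asymp g$ means $cg\le f\le Cg$.

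By the spectral theorem,
\[
\tau(t):=\int_\F k(z,z,t)\dd z=\int_{[0,\infty)}\mathrm{e}^{-t\lambda}\dd\sigma(\lambda),
\]
where $\sigma$ is a positive measure whose support is the spectrum of $P$. Since $0\in\supp\sigma$, we have $\tau'(t)/\tau(t)\to0$ as $t\to\infty$. The parabolic Harnack inequality then gives, for every compact set $K$,
\begin{equation}\label{eqktau}
k(x,y,t)\asymp\tau(t)\qquad x,y\in K,\ t\ge2 .
\end{equation}
Thus \eqref{eqdiv} does not depend on $x$, and is equivalent to $\int_{[0,1]}\lambda^{-2}\dd\sigma=\infty$.

Let $Q$ be the quadratic form of $P$ on $H^1(M)$. For every $u\in\mathcal{C}_P(M)$ we have the ground state representation
\begin{equation}\label{eqgsr}
Q[f]=\int_M u^2\,|\nabla(f/u)|^2\dd x .
\end{equation}
We allow $f$ to take values in a real separable Hilbert space, in which case $Q[f]$ is the sum over the coordinates.

Fix a nonzero function $0\le\chi\in C_0^\infty(M)$, and set
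\[
\ell(f)=\int_M\chi f\dd x,\qquad \X=\{u\in\mathcal{C}_P(M):\ell(u)=1\}.
\]
The set $\X$ is nonempty, and by the Harnack inequality it is compact for locally uniform convergence. On $\X$ this topology coincides with that of $L^2_{\mathrm{loc}}$. The group acts on $\X$ by the homeomorphisms $\gamma\cdot u=\gamma u/\ell(\gamma u)$.

\begin{definition}
A finite positive measure $\nu$ on $\X$ is \emph{conformal} if
\begin{equation}\label{eqconf}
\int\Phi(\gamma\cdot u)\,\ell(\gamma u)^2\dd\nu(u)=\int\Phi\dd\nu
\qquad\text{for all }\gamma\in\Gamma,\ \Phi\in C(\X).
\end{equation}
For any finite measure $\nu$ on $\X$ we put $a_\nu(x,y)=\int u(x)u(y)\dd\nu(u)$.
\end{definition}

The first lemma says that a function of small energy is locally almost proportional to \emph{every} positive solution.

\begin{lemma}\label{lemkey}
For every $K\Subset M$ there is a constant $C_K$ such that
\[
\sum_{\gamma\in\Gamma}\big\|\gamma f-\ell(\gamma f)\,\gamma\cdot u\big\|^2_{L^2(K)}\le C_K\,Q[f]
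\qquad\text{for all } u\in\X,\ f\in H^1(M).
\]
\end{lemma}

\begin{proof}
We may assume that $f$ is scalar, and that $K$ is a smooth connected domain containing $\supp\chi$. Let $v\in\X$ and $w\in H^1(K)$. Let $m$ be the mean of $w/v$ over $K$, and put $r=w-mv$. Then $w-\ell(w)v=r-\ell(r)v$. Since $v\asymp1$ on $K$, uniformly in $v\in\X$, the Poincar\'e inequality gives
\[
\|w-\ell(w)v\|_{L^2(K)}^2\le C\|r\|^2_{L^2(K)}\le C\int_Kv^2|\nabla(w/v)|^2\dd x .
\]
For $w=\gamma f$ and $v=\gamma\cdot u$, the last integral equals $\int_{\gamma^{-1}K}u^2|\nabla(f/u)|^2\dd x$. The sets $\gamma^{-1}K$ have bounded overlap, so the claim follows from \eqref{eqgsr}.
\end{proof}

Put $\|f\|_*^2=\sum_\gamma|\ell(\gamma f)|^2$. The Cauchy--Schwarz inequality and Lemma~\ref{lemkey} with $K=\F$ give
\begin{equation}\label{eqnorms}
c\|f\|_*^2\le\|f\|_2^2\le C\big(\|f\|_*^2+Q[f]\big).
\end{equation}
With $f\in H^1(M)$ and $u\in\X$ we associate a measure on $\X$ and a kernel on $M\times M$:
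\[
\nu_{f,u}=\sum_\gamma|\ell(\gamma f)|^2\,\delta_{\gamma\cdot u},\qquad
a_f(x,y)=\sum_\gamma\langle\gamma f(x),\gamma f(y)\rangle .
\]

\begin{lemma}\label{lemlimit}
Suppose that $\|f_n\|_*=1$ and $Q[f_n]\to0$. After passing to a subsequence, there is a probability measure $\nu$ on $\X$ such that
\begin{itemize}
\item[(a)] $\nu_{f_n,u}\to\nu$ weakly, for every $u\in\X$;
\item[(b)] $\nu$ is conformal;
\item[(c)] $a_{f_n}\to a_\nu$ in $L^2_{\mathrm{loc}}(M\times M)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix $u\in\X$ and pass to a subsequence along which $\nu_{f_n,u}\to\nu$. For $u'\in\X$ and $K\Subset M$, Lemma~\ref{lemkey} gives
\[
\sum_\gamma|\ell(\gamma f_n)|^2\,\|\gamma\cdot u-\gamma\cdot u'\|^2_{L^2(K)}\le4C_KQ[f_n]\to0 .
\]
Every $\Phi\in C(\X)$ is uniformly continuous. Hence $\nu_{f_n,u'}(\Phi)-\nu_{f_n,u}(\Phi)\to0$.

(b) Fix $\eta\in\Gamma$. Lemma~\ref{lemkey} with $K\supset\eta^{-1}\supp\chi$ gives
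\[
\sum_\gamma\big|\ell(\eta\gamma f_n)-\ell(\gamma f_n)\,\ell(\eta(\gamma\cdot u))\big|^2\to0 .
\]
Therefore
\[
\int\Phi(\eta\cdot v)\,\ell(\eta v)^2\dd\nu_{f_n,u}(v)
=\sum_\gamma\Phi(\eta\gamma\cdot u)\,|\ell(\eta\gamma f_n)|^2+o(1)
=\nu_{f_n,u}(\Phi)+o(1),
\]
and \eqref{eqconf} follows in the limit.

(c) Consider the vector-valued maps $x\mapsto(\gamma f_n(x))_\gamma$ and $x\mapsto(\ell(\gamma f_n)\,(\gamma\cdot u)(x))_\gamma$. The second is bounded on $K$, uniformly in $n$, and by Lemma~\ref{lemkey} their difference tends to zero in $L^2(K)$. Their Gram kernels are $a_{f_n}$ and $a_{\nu_{f_n,u}}$, so the difference of these kernels tends to zero in $L^2(K\times K)$. By (a), $a_{\nu_{f_n,u}}\to a_\nu$ pointwise and boundedly on $K\times K$.
\end{proof}

\begin{proposition}\label{propreduce}
Suppose that some nonempty closed $\Gamma$-invariant set $\mathcal{Y}\subset\X$ carries at most one conformal probability measure. Then it carries exactly one, say $\nu$, and
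\begin{equation}\label{eqlimit}
\lim_{t\to\infty}\frac{k(x,y,t)}{k(x_0,y_0,t)}=\frac{a_\nu(x,y)}{a_\nu(x_0,y_0)}
\end{equation}
locally uniformly in $M\times M$. In particular, Conjecture~\ref{conjD} holds.
\end{proposition}

\begin{proof}
Define $f_t:M\to L^2(\F)$ by $f_t(x)=k(x,\cdot,t/2)|_\F$. The semigroup property gives
\[
a_{f_t}(x,y)=k(x,y,t),\qquad\|f_t\|_2^2=\tau(t),\qquad Q[f_t]=-\tau'(t)=o(\tau(t)).
\]
By \eqref{eqnorms}, $\|f_t\|_*^2\asymp\tau(t)$ for large $t$. So Lemma~\ref{lemlimit} applies to $f_t/\|f_t\|_*$ along any sequence of times tending to infinity. Taking $u\in\mathcal{Y}$ in (a), we see that the limit measure is carried by $\mathcal{Y}$. It is conformal, and hence it does not depend on the sequence.

By (c), $k(\cdot,\cdot,t)/\|f_t\|_*^2\to a_\nu$ in $L^2_{\mathrm{loc}}$. These functions are equicontinuous on compact sets, by \eqref{eqktau} and interior parabolic estimates. Thus the convergence is locally uniform. Finally, $a_\nu$ is a positive solution in each variable.
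\end{proof}

\section{The divergent case}\label{secdiv}

We come to the main result. The subgroup $A$ below may be trivial, and then the hypothesis is just \eqref{eqdiv}.

\begin{theorem}\label{thmmain}
Let $A$ be an amenable normal subgroup of $\Gamma$, and assume that the operator induced by $P$ on $M/A$ is divergent. Then Davies' conjecture holds for $P$ in $M$. The limit is given by \eqref{eqlimit}, where $\nu$ is the unique conformal probability measure carried by the $A$-invariant elements of $\X$.
\end{theorem}

\begin{proof}
The bottom of the spectrum of a Schr\"odinger operator is preserved by an amenable covering \cite{BMP}. Hence the set $\mathcal{Y}$ of $A$-invariant elements of $\X$ is nonempty. It is closed, and it is $\Gamma$-invariant because $A$ is normal. Moreover, $\mathcal{Y}$ is the space $\X$ associated with $M/A$, the group $\Gamma/A$ and the function $\sum_{\alpha\in A}\alpha\chi$, and the two notions of conformal measure agree. By Proposition~\ref{propreduce}, it suffices to prove the following claim: \emph{if $P$ is divergent in $M$, then $\X$ carries at most one conformal probability measure.}

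If $P$ is critical, then $\X$ is a single point. So assume that $P$ is subcritical. For $0\le\lambda\le1$ let $G_\lambda$ be the Green operator of $P+\lambda$, and put
\[
\chi_\gamma=\gamma\chi,\qquad g(\gamma,\eta)=\langle\chi_\gamma,G_\lambda\chi_\eta\rangle,\qquad
U(\gamma)=\langle\chi_\gamma,u\rangle=\ell(\gamma^{-1}u)\quad(u\in\X).
\]
The function $g$ is symmetric and $\Gamma$-invariant. Uniformly in $\lambda,u,\gamma,\eta$ we have
\begin{equation}\label{eqH}
u\asymp U(\gamma)\quad\text{and}\quad G_\lambda\chi_\eta\le Cg(\gamma,\eta)\qquad\text{on }\supp\chi_\gamma .
\end{equation}
Both follow from the elliptic Harnack inequality, except for finitely many values of $\gamma^{-1}\eta$ in the second estimate. For those we use $G_1\chi_\eta\le G_\lambda\chi_\eta\le G_0\chi_\eta$. For $\lambda>0$ set
\[
J_\lambda=\sum_\gamma g(e,\gamma)^2=\|G_\lambda\chi\|_*^2,\qquad
S_\lambda(u)=\sum_\gamma g(e,\gamma)^2\,U(\gamma)^2 .
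\]

\emph{Step 1: a moment inequality.} Let $0\le W\in C_0^\infty(M)$ and $u\in\X$. We claim that
\begin{equation}\label{eqKac}
\langle\chi,G_\lambda(Wu)\rangle^2\le2\,\big\langle\chi,G_\lambda\big(W\,G_\lambda(Wu)\big)\big\rangle .
\end{equation}
Let $\Omega$ be a smooth bounded domain containing the supports of $\chi$ and $W$. Let $G^\Omega_\lambda$ be the Dirichlet Green operator of $P+\lambda$ in $\Omega$, and put $v=G_\lambda^\Omega(Wu)$. A direct computation gives
\[
(P+\lambda)(v^2/u)=2Wv-\lambda v^2/u-2u|\nabla(v/u)|^2\le2Wv .
\]
By the maximum principle, $v^2/u\le2G_\lambda^\Omega(Wv)$. Also $\ell(v)^2\le\ell(u)\ell(v^2/u)=\ell(v^2/u)$. Letting $\Omega$ increase to $M$, we obtain \eqref{eqKac}.

\emph{Step 2: a bound for $S_\lambda^2$.} Let $E\subset\Gamma$ be finite, and put
\[
b_\gamma=g(e,\gamma)U(\gamma),\qquad W=\sum_{\gamma\in E}b_\gamma\chi_\gamma,\qquad B=\sum_{\gamma\in E}b_\gamma^2 .
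\]
By \eqref{eqH}, $\langle\chi,G_\lambda(Wu)\rangle\ge cB$. By \eqref{eqH} and the Cauchy--Schwarz inequality, the right-hand side of \eqref{eqKac} is at most
\[
C\sum_{\gamma,\eta\in E}b_\gamma b_\eta\,g(e,\gamma)g(\gamma,\eta)U(\eta)
\le CB\Big(\sum_{\gamma,\eta}g(e,\gamma)^2g(\gamma,\eta)^2U(\eta)^2\Big)^{1/2}.
\]
We divide by $B$ and let $E$ increase to $\Gamma$. This gives
\begin{equation}\label{eqsecond}
S_\lambda(u)^2\le C\sum_{\gamma,\eta}g(e,\gamma)^2g(\gamma,\eta)^2U(\eta)^2 .
\end{equation}

Let $\nu$ be a conformal probability measure. Applying \eqref{eqconf} to $\gamma^{-1}$ and to the function $u\mapsto\Phi(\gamma\cdot u)$, we get
\begin{equation}\label{eqRN}
\int\Phi(\gamma\cdot u)\dd\nu(u)=\int\Phi(u)\,U(\gamma)^2\dd\nu(u).
\end{equation}
In particular $\int U(\eta)^2\dd\nu=1$ for all $\eta$. Integration of \eqref{eqsecond} therefore yields
\begin{equation}\label{eqL2}
\int S_\lambda^2\dd\nu\le CJ_\lambda^2 .
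\end{equation}

\emph{Step 3: a measure that is absolutely continuous with respect to all conformal measures.} By \eqref{eqdiv} and \eqref{eqktau},
\[
\|G_\lambda\chi\|_2^2=\int_0^\infty t\,\mathrm{e}^{-\lambda t}\langle\chi,\mathrm{e}^{-tP}\chi\rangle\dd t\to\infty\qquad\text{as }\lambda\searrow0 ,
\]
whereas $Q[G_\lambda\chi]\le\langle\chi,G_0\chi\rangle<\infty$. So $J_\lambda\to\infty$ by \eqref{eqnorms}. Lemma~\ref{lemlimit} provides a sequence $\lambda_n\searrow0$ and a probability measure $\nu_\infty$ such that the functions $f_n=J_{\lambda_n}^{-1/2}G_{\lambda_n}\chi$ satisfy $\nu_{f_n,u}\to\nu_\infty$ for \emph{every} $u\in\X$.

Let $\nu$ be any conformal probability measure, and let $\Phi\in C(\X)$. Since $\ell(\gamma G_\lambda\chi)=g(e,\gamma)$, bounded convergence and \eqref{eqRN} give
\[
\nu_\infty(\Phi)=\lim_{n\to\infty}\int\nu_{f_n,u}(\Phi)\dd\nu(u)
=\lim_{n\to\infty}\int\Phi\,\frac{S_{\lambda_n}}{J_{\lambda_n}}\dd\nu .
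\]
By \eqref{eqL2}, $|\nu_\infty(\Phi)|\le C\|\Phi\|_{L^2(\nu)}$. Hence $\nu_\infty\ll\nu$.

\emph{Step 4: uniqueness.} Suppose that $\nu_1\ne\nu_2$ are conformal probability measures. Condition \eqref{eqconf} says that a measure is fixed by certain maps, each of which multiplies by a positive density and then pushes forward by a homeomorphism. Such maps preserve the Jordan decomposition. Thus $(\nu_1-\nu_2)^+$ and $(\nu_1-\nu_2)^-$ are nonzero, conformal and mutually singular. By Step~3, $\nu_\infty$ is absolutely continuous with respect to both, which is impossible.
\end{proof}

\section{Davies' conjecture and rapid decay}\label{secRD}

We now give a condition on the group alone that implies divergence. Let $\Gamma$ be a finitely generated group with a word metric $d$ and balls $B_R=\{\gamma:|\gamma|\le R\}$. Write $\|f\|_\op$ for the norm of convolution by $f$ on $\ell^2(\Gamma)$.

\begin{definition}
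The group $\Gamma$ has \emph{rapid decay of degree $s$}, in short $\RD(s)$, if
\[
\|f\|_\op\le CR^s\|f\|_2\qquad\text{whenever }R\ge1\text{ and }\supp f\subset B_R .
\]
\end{definition}

It is enough to test nonnegative $f$. We shall use three elementary facts.
\begin{itemize}
\item[(R1)] If $|B_R|\le CR^{2s}$, then $\Gamma$ has $\RD(s)$. Indeed, $\|f\|_\op\le\|f\|_1$.
\item[(R2)] If a subgroup of finite index has $\RD(s)$, so does $\Gamma$. To see this, split $f$ along the cosets.
\item[(R3)] If $Z\cong\mathbb{Z}$ is an undistorted normal subgroup and $\Gamma/Z$ has $\RD(s)$, then $\Gamma$ has $\RD(s+\frac12)$. Indeed, the push-forward $\bar f$ of $f\ge0$ satisfies $\|f\|_\op\le\|\bar f\|_\op$. Also $\|\bar f\|_2\le CR^{1/2}\|f\|_2$, since a coset of $Z$ meets $B_R$ in at most $CR$ points.
\end{itemize}

\begin{theorem}\label{thmRD}
If $\Gamma$ has $\RD(2)$, then every periodic operator $P$ is divergent in $M$. Consequently, Davies' conjecture holds whenever $\Gamma/A$ has $\RD(2)$ for some amenable normal subgroup $A$.
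\end{theorem}

\begin{proof}
Let $\phi$ be an even real Schwartz function with $\phi(0)=1$ whose Fourier transform is supported in $[-1,1]$. For $R\ge1$ put $T=\phi(R\sqrt P)$. Then $\|T\|\ge1$, because $0$ is in the spectrum. By the finite propagation speed of the wave equation \cite{CGT}, the kernel of $T$ vanishes at distance larger than $R$ from the diagonal.

Let $f(\gamma)$ be the Hilbert--Schmidt norm of $\mathbf{1}_\F T\mathbf{1}_{\gamma\F}$. Then $f$ is supported in $B_{CR}$, and $\|f\|_2^2=\int\phi(R\sqrt\lambda)^2\dd\sigma$. Since $T$ commutes with $\Gamma$, we have $\|T\|\le\|f\|_\op$. Hence
\begin{equation}\label{eqlower}
1\le C\int R^4\phi(R\sqrt\lambda)^2\dd\sigma(\lambda)\qquad\text{for all }R\ge1.
\end{equation}
Suppose that $\int_{[0,1]}\lambda^{-2}\dd\sigma<\infty$. For every $N$, the integrand in \eqref{eqlower} is at most $C_N\lambda^{-2}(1+R^2\lambda)^{-N}$. Moreover, $\sigma([0,\lambda])$ grows polynomially, because $\tau(t)=O(t^{-\dim M/2})$ as $t\to0$. By dominated convergence the integral tends to $0$ as $R\to\infty$, a contradiction. The last assertion follows by applying this to $M/A$ and using Theorem~\ref{thmmain}.
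\end{proof}

To verify $\RD(2)$ we need a combination lemma that loses nothing in the degree.

\begin{lemma}\label{lemcomb}
Let $H_1,\dots,H_m$ be finitely generated undistorted subgroups of $\Gamma$ with $\RD(s)$, where $s\ne3/2$. Let $\mathcal{V}$ be the disjoint union of the coset spaces $\Gamma/H_i$. Suppose that there are maps $\pi_v:\Gamma\to v$ for $v\in\mathcal{V}$, and sets $\I(x,y)\subset\mathcal{V}$ for $x,y\in\Gamma$, such that
\begin{itemize}
\item[(i)] $\pi_{\gamma v}(\gamma x)=\gamma\pi_v(x)$ and $\I(\gamma x,\gamma y)=\gamma\I(x,y)$;
\item[(ii)] $\I(x,y)\cap\I(y,z)\cap\I(z,x)\ne\emptyset$ for all $x,y,z$;
\item[(iii)] $\sum_{v\in\I(x,y)}\big(1+d(\pi_vx,\pi_vy)\big)\le C(1+d(x,y))$ for all $x,y$.
\end{itemize}
Then $\Gamma$ has $\RD(s')$, where $s'=\max\{s,3/2\}$.
\end{lemma}

\begin{proof}
Let $f_1,f_2,f_3\ge0$ be supported in $B_R$. We first show that
\begin{equation}\label{eqtri}
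(f_1*f_2*f_3)(e)\le CR^{s'}\|f_1\|_2\|f_2\|_2\|f_3\|_2 .
\end{equation}
The left-hand side is the sum of $f_1(x^{-1}y)f_2(y^{-1}z)f_3(z^{-1}x)$ over the $\Gamma$-orbits of triples $(x,y,z)$. By (ii), it is at most the same sum over the orbits of quadruples $(x,y,z,v)$ with $v\in\I(x,y)\cap\I(y,z)\cap\I(z,x)$. It suffices to treat those with $v\in\Gamma/H$, for one $H=H_i$.

Let $D=\{a\in\Gamma:\pi_Ha=e\}$. By (i), every element of $\Gamma$ is uniquely of the form $ha$ with $h\in H$ and $a\in D$. So each orbit has a unique representative
\[
(a,\ h_1b,\ h_1h_2c,\ H),\qquad a,b,c\in D,\quad h_1,h_2\in H .
\]
Put $h_3=(h_1h_2)^{-1}$. For $h\in H$, define $f_j^{ab}(h)=f_j(a^{-1}hb)$ if $H\in\I(a,hb)$, and $f_j^{ab}(h)=0$ otherwise. By (i), the sum to be estimated is
\[
\sum_{a,b,c\in D}\ \sum_{h_1h_2h_3=e}f_1^{ab}(h_1)\,f_2^{bc}(h_2)\,f_3^{ca}(h_3).
\]

For $r=1,2,4,\dots$, consider the terms with $r\le1+\min_j|h_j|<2r$. Let $A_j(a,b)$ be the $\ell^2(H)$-norm of the restriction of $f_j^{ab}$ to $\{1+|h|\ge r\}$. One of the $h_j$ has length less than $2r$, and the inner sum is cyclically symmetric. So $\RD(s)$ for $H$ bounds the contribution of these terms by
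\[
Cr^s\sum_{a,b,c}A_1(a,b)A_2(b,c)A_3(c,a)\le Cr^s\prod_{j=1}^3\Big(\sum_{a,b}A_j(a,b)^2\Big)^{1/2}.
\]

Fix $w\in B_R$, and consider the triples $(a,h,b)$ with $a^{-1}hb=w$, $H\in\I(a,hb)$ and $1+|h|\ge r$. For such a triple, the coset $v=a^{-1}H$ lies in $\I(e,w)$, and $\pi_ve=a^{-1}$, $\pi_vw=a^{-1}h$. Thus $v$ determines the triple, and $1+d(\pi_ve,\pi_vw)\ge r$. By (iii) there are at most $CR/r$ such triples, and none if $r>CR$. Hence $\sum_{a,b}A_j(a,b)^2\le C(R/r)\|f_j\|_2^2$. Since $s\ne3/2$, the sum of $r^s(R/r)^{3/2}$ over dyadic $r\le CR$ is at most $CR^{s'}$. This proves \eqref{eqtri}.

Now let $f\ge0$ be symmetric and supported in $B_R$, and put $N_j=\|f^{*2^j}\|_2$. By \eqref{eqtri} and duality, $N_{j+1}\le C(2^jR)^{s'}N_j^2$. Therefore
\[
\|f\|_\op=\lim_{j\to\infty}N_j^{2^{-j}}\le N_0\prod_{j\ge0}\big(C2^{js'}R^{s'}\big)^{2^{-j-1}}\le CR^{s'}\|f\|_2 .
\]
A general $f\ge0$ is dominated by the symmetric function $f(\gamma)+f(\gamma^{-1})$.
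\end{proof}

Condition (i) costs nothing in the applications, since we may choose $\pi_v(e)$ and $\I(e,y)$ and then translate.

\begin{corollary}\label{correl}
A hyperbolic group has $\RD(3/2)$. A group that is hyperbolic relative to finitely many finitely generated subgroups with $\RD(2)$ has $\RD(2)$.

In particular, Davies' conjecture holds for every periodic operator if, for some amenable normal subgroup $A$, the group $\Gamma/A$ is hyperbolic, or is hyperbolic relative to subgroups of polynomial growth of degree at most four.
\end{corollary}

\begin{proof}
We regard a hyperbolic group as hyperbolic relative to the trivial subgroup, which has $\RD(0)$. Peripheral subgroups are undistorted, and there is a constant $\varrho$ such that for each geodesic triangle some peripheral coset lies within distance $\varrho$ of all three sides \cite{DS,DS2}.

Let $\I(x,y)$ be the set of peripheral cosets within distance $\varrho$ of a chosen geodesic from $x$ to $y$, and let $\pi_v$ be a nearest point projection to $v$. Then (ii) holds, and $\#\I(x,y)\le C(1+d(x,y))$. By Sisto's distance formula \cite{Si}, there is $L$ such that the sum of all the distances $d(\pi_vx,\pi_vy)$ exceeding $L$ is at most $C(1+d(x,y))$. This gives (iii), and Lemma~\ref{lemcomb} applies. The last assertion follows from (R1) and Theorem~\ref{thmRD}.
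\end{proof}

\section{The three-dimensional case}\label{sec3}

Call a closed three-manifold \emph{exceptional} if it, or its orientation cover when it is not orientable, is a nontrivial connected sum with a summand modelled on Sol. Such a manifold contains an essential sphere, so it is not aspherical. We refer to \cite{AFW} for the geometrization theorem and for the standard facts on three-manifolds used below.

\begin{theorem}\label{thm3}
Let $N$ be a closed connected manifold of dimension at most three which is not exceptional. Then for every Riemannian metric and every smooth potential on $N$, Davies' conjecture holds on the universal covering of $N$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thmRD}, it suffices to show that $\Gamma=\pi_1(N)$ is amenable or has $\RD(2)$. In dimension at most two, $\Gamma$ is virtually abelian or hyperbolic. So let $\dim N=3$. By (R2) we may assume that $N$ is orientable.

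If $N$ is modelled on Sol, then $\Gamma$ is amenable. Otherwise $\Gamma$ is the free product of the fundamental groups of the prime summands, none of which is modelled on Sol. A free product is hyperbolic relative to its factors. By Corollary~\ref{correl}, it remains to prove $\RD(2)$ when $N$ is prime and not modelled on Sol.

\emph{Geometric manifolds.} For the geometries $S^3$, $S^2\times\mathbb{R}$, $\mathbb{R}^3$ and Nil, the group has polynomial growth of degree at most four, and (R1) applies. For $\mathbb{H}^3$, it is hyperbolic. For $\mathbb{H}^2\times\mathbb{R}$ and $\widetilde{\mathrm{SL}}_2$, it is virtually a central extension of a hyperbolic surface group by $\mathbb{Z}$, and the center is undistorted \cite{Ge}. So (R2) and (R3) give $\RD(2)$.

\emph{Nongeometric manifolds.} After passing to a finite cover, $N$ is cut by incompressible tori into pieces of two kinds. A piece is either a truncated cusped hyperbolic manifold, or a product $\Sigma\times S^1$, where $\Sigma$ is a compact hyperbolic surface with geodesic boundary. The gluing maps are affine, and the circle fibers on the two sides of a torus are never parallel. The fundamental group of a piece is hyperbolic relative to copies of $\mathbb{Z}^2$, or is the product of a free group and $\mathbb{Z}$. In both cases it has $\RD(2)$.

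The lifts of the tori, called \emph{walls}, cut the universal covering $M$ into \emph{chambers}, and the dual graph is a tree. By Kapovich and Leeb \cite[Theorem~1.1]{KL}, $M$ is bi-Lipschitz homeomorphic to the universal covering of a nonpositively curved manifold, by a map preserving this decomposition. In particular, the chambers are undistorted. We claim the following.

\smallskip
$(*)$ \emph{If $W_1,W_2,W_3$ are consecutive walls along a geodesic of the tree, there is a point $q\in W_2$ such that}
\[
d(p,q)\le C\big(1+d(p,W_1)+d(p,W_3)\big)\qquad\text{for all }p\in W_2 .
\]

To prove $(*)$, give the chamber $X$ between $W_1$ and $W_2$ its model metric. If $X$ is $\mathbb{H}^3$ with disjoint horoballs removed, then the orthogonal projection $X\to W_2$ is $1$-Lipschitz for the path metrics, and maps $W_1$ to a set of diameter at most $1$. So $p$ lies within $C(1+d(p,W_1))$ of a point that depends only on $W_1$ and $W_2$, and $(*)$ follows. The same holds if the chamber between $W_2$ and $W_3$ is hyperbolic.

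If $X=\widetilde\Sigma\times\mathbb{R}$, the projection $X\to W_2$ is again $1$-Lipschitz. It maps $W_1$ into a uniformly bounded neighborhood of a fiber, because distinct boundary geodesics of $\widetilde\Sigma$ are a definite distance apart. So, within the plane $W_2$, the point $p$ is at distance at most $C(1+d(p,W_1))$ from this fiber. If both chambers are products, we obtain two lines in $W_2$ which meet at an angle bounded away from zero, and we take $q$ to be their intersection. This proves $(*)$.

We now apply Lemma~\ref{lemcomb}. Let $H_1,\dots,H_m$ be the stabilizers of representatives of the orbits of chambers, so that $\mathcal{V}$ is the vertex set of the tree. Fix $o\in M$ outside the walls, and identify $x\in\Gamma$ with $xo\in M$. The word metric and the Riemannian distance are then quasi-isometric, and each coset $v$ is at bounded Hausdorff distance from its chamber.

Let $\I(x,y)$ be the set of vertices on the geodesic of the tree joining the chambers of $x$ and $y$. Condition (ii) holds because a tree has medians. Given $x$ and $v$, consider the geodesic of the tree from the chamber of $x$ to $v$. If it crosses at least three walls, let $q$ be the point given by $(*)$ for the last three. Otherwise let $q=x$. Define $\pi_v(x)$ to be a point of $v$ nearest to $q$.

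To check (iii), let $\I(x,y)=\{v_0,\dots,v_n\}$, and let $W_j$ be the wall between $v_{j-1}$ and $v_j$. A shortest path in $M$ from $p_0=x$ to $p_{n+1}=y$ first meets $W_1,\dots,W_n$ at points $p_1,\dots,p_n$, in this order. Put $l_j=d(p_j,p_{j+1})$ for $0\le j\le n$, and $l_j=0$ otherwise. Then $\sum_jl_j=d(x,y)$. Also $n\le C(1+d(x,y))$, since distinct walls are a definite distance apart.

Let $q$ be the point used to define $\pi_{v_j}(x)$. Then $d(q,p_j)\le C(1+l_{j-2}+l_{j-1})$. For $j\ge3$ this follows from $(*)$ with $p=p_{j-1}$, and for $j\le2$ it is clear. As $p_j$ is at bounded distance from $v_j$, we get
\[
d(\pi_{v_j}x,\,p_j)\le C(1+l_{j-2}+l_{j-1}).
\]
In the same way, $d(\pi_{v_j}y,\,p_{j+1})\le C(1+l_{j+1}+l_{j+2})$. Hence
\[
d(\pi_{v_j}x,\pi_{v_j}y)\le C(1+l_{j-2}+\dots+l_{j+2}).
\]
Summing over $j$ gives (iii). Thus $\Gamma$ has $\RD(2)$.
\end{proof}

\section{On random walks and the optimality of the criterion}\label{secwalk}

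Let $\Gamma$ now be any countable group. Let $\mu$ be a symmetric probability measure whose support generates $\Gamma$ and contains $e$, and put $\rho=\|\mu\|_\op$. The walk has the \emph{strong ratio limit property} if $\mu^{*n}(\gamma)/\mu^{*n}(e)$ converges for every $\gamma\in\Gamma$.

\begin{theorem}\label{thmwalk}
If $\sum_nn\rho^{-n}\mu^{*n}(e)=\infty$, then the walk has the strong ratio limit property. The series diverges whenever $\mu$ is finitely supported and $\Gamma$ has $\RD(2)$.
\end{theorem}

\begin{proof}
Take $M=\Gamma$, $\chi=\delta_e$ and $Pf(x)=f(x)-\rho^{-1}\sum_y\mu(x^{-1}y)f(y)$. Let $\X$ be the set of positive functions with $Pu\ge0$ and $u(e)=1$. It is nonempty and compact for pointwise convergence, and it is a single point if $\sum_n\rho^{-n}\mu^{*n}(e)=\infty$ \cite[\S7]{W}. For $u\in\X$, the ratio $u(x)/u(y)$ is bounded in terms of $x^{-1}y$. In place of \eqref{eqgsr} we have
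\[
Q[f]\ge\frac1{2\rho}\sum_{x,y}\mu(x^{-1}y)\,u(x)u(y)\Big|\frac{f(x)}{u(x)}-\frac{f(y)}{u(y)}\Big|^2 .
\]
So Lemmas~\ref{lemkey} and~\ref{lemlimit} hold, with the same proofs, for finite sets $K$.

In the proof of Theorem~\ref{thmmain}, the estimates \eqref{eqH} become identities. Inequality \eqref{eqKac} states that $(\mathbb{E}Y)^2\le\mathbb{E}Y^2$ for $Y=\int W(X_t)\dd t$, where $X_t$ is the sub-Markov chain started at $e$ with generator $-u^{-1}(P+\lambda)u$. Finally,
\[
\lim_{\lambda\searrow0}\|G_\lambda\delta_e\|_2^2=\sum_n(n+1)\rho^{-n}\mu^{*n}(e)=\infty .
\]
Steps 2--4 are unchanged, and there is a unique conformal probability measure $\nu$.

Let $f_n=\mu^{*n}/\|\mu^{*n}\|_2$. Since $\mu(e)>0$, the number $-\rho$ is not in the spectrum of $\mu$, and the spectral theorem gives $\|Pf_n\|_2\to0$. By Lemma~\ref{lemlimit},
\[
\mu^{*2n}(\gamma)/\mu^{*2n}(e)=a_{f_n}(e,\gamma)\to a_\nu(e,\gamma).
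\]
Odd times follow from $|\rho^{-1}\mu^{*(2n+1)}(\gamma)-\mu^{*2n}(\gamma)|\le\|Pf_n\|_2\,\mu^{*2n}(e)$.

For the last assertion, write $1-\lambda=\cos\theta$. For an integer $R\ge1$, the function $\big(\sin(R\theta/2)/(R\sin(\theta/2))\big)^4$ is a polynomial in $\lambda$ of degree less than $2R$. It equals $1$ at $\lambda=0$ and is at most $\min\{1,4(R^2\lambda)^{-2}\}$. Use it in place of $\phi(R\sqrt\lambda)$ in the proof of Theorem~\ref{thmRD}.
\end{proof}

The weight $n$ cannot be improved. The example below rests on the spectrally degenerate regime of free products, which was discovered by Cartwright \cite{Ca}.

\begin{theorem}\label{thmsharp}
Let $w(n)$ be a positive nondecreasing sequence tending to infinity. There is a pair $(\Gamma,\mu)$ as above such that $\sum_nw(n)\,n\rho^{-n}\mu^{*n}(e)=\infty$ and the strong ratio limit property fails.
\end{theorem}

\begin{proof}
Put $\beta_j=2^{-j-5}$ and $\varepsilon_0=1$. For $j\ge1$ choose negative integer powers $\varepsilon_j$ of $2$ with
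\[
\varepsilon_j\le\beta_j^2\varepsilon_{j-1},\qquad w(\lceil\varepsilon_j^{-1/2}\rceil)\ge j/\beta_j ,
\]
and put $m_j=\beta_j\varepsilon_j^2$. For $i=1,2$, let $\Gamma_i$ be the increasing union of elementary abelian $2$-groups $H_j$ of order $1/m_j$, where $j\equiv i\pmod2$. Let $\Pi_j$ be the uniform measure on $H_j$, and set
\[
\mu_i=(1-\varepsilon_i)\Pi_i+\sum_{j\equiv i}(\varepsilon_j-\varepsilon_{j+2})\Pi_{j+2}.
\]
The $\Pi_j$ act as nested projections of trace $m_j$. So the spectral measure of $1-\mu_i$ at $\delta_e$ is
\[
\sigma_i=(1-m_i)\delta_1+\sum_{j\equiv i}(m_j-m_{j+2})\delta_{\varepsilon_j}.
\]
Let $c_i=\int\lambda^{-1}\dd\sigma_i\in[1,2]$, $\kappa=c_1+c_2$ and $L_i=c_i(1-\mu_i)$. On $\Gamma=\Gamma_1*\Gamma_2$ take $\mu=(c_1\mu_1+c_2\mu_2)/\kappa$, so that $L=L_1+L_2=\kappa(1-\mu)$.

For $\omega\ge0$ put
\[
h_i(\omega)=\int(c_i\lambda+\omega)^{-1}\dd\sigma_i,\qquad D_i=-h_i',\qquad E_i=h_i'' .
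\]
Then $h_i(0)=1$ and $E_i(0)=\infty$. Moreover,
\[
h_i\ge\frac{1-m_i}{c_i+\omega},\qquad D_i\le\frac{1+\sum_j\beta_j}{(c_i+\omega)^2},
\qquad\text{so that}\quad D_i\le\tfrac32h_i^2 .
\]
For $0<\xi<1$ define $\omega_i(\xi)$ by $h_i(\omega_i)=\xi$, and let $z(\xi)=\omega_1+\omega_2-1/\xi$. With primes now denoting derivatives in $\xi$, we have
\[
\omega_i'=-1/D_i,\qquad\omega_i''=E_i/D_i^3,\qquad z'\le-1/(3\xi^2).
\]
So $z$ decreases from $\infty$ to $-1$, and its inverse $\xi(z)$ is analytic. As $\xi\nearrow1$, the derivatives $\omega_i'$ and $z'$ have finite nonzero limits, while $\omega_i''\to\infty$.

The formula for Green functions on free products \cite[\S9]{W} states that, for large $z$,
\[
\langle(L+z)^{-1}\delta_e,\delta_x\rangle=\langle(L_i+\omega_i)^{-1}\delta_e,\delta_x\rangle\qquad x\in\Gamma_i .
\]
By Pringsheim's theorem it extends to all $z>-1$. In particular,
\[
\langle(L+z)^{-1}\delta_e,\delta_e\rangle=\xi,\qquad\langle L_1(L+z)^{-1}\delta_e,\delta_e\rangle=1-\omega_1\xi .
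\]
Since $\partial_z^2\xi=-z''/(z')^3\to\infty$ as $z\searrow-1$, the bottom of the spectrum of $L$ is $1$. That is, $\rho=1-1/\kappa$.

Suppose that the strong ratio limit property holds. As $\mu$ is positive definite, $\mu^{*n}(x)\le\mu^{*n}(e)$ for all $x$. So $(\mu_1*\mu^{*n})(e)/\mu^{*n}(e)$ converges, by dominated convergence. We have
\begin{equation}\label{eqabel}
\partial_z^2(L+z)^{-1}=\sum_n(n+1)(n+2)\,\kappa^n(\kappa+z)^{-n-3}\mu^{*n},
\end{equation}
and the value of this series at $e$ tends to infinity as $z\searrow-1$. Abel's theorem for ratios then shows that
\[
\frac{\partial_z^2(\omega_1\xi)}{\partial_z^2\xi}=(\omega_1\xi)'-z'\,\frac{(\omega_1\xi)''}{z''}
\]
has a limit. Since $(\omega_1\xi)''=\xi\omega_1''+O(1)$ and $z''=\omega_1''+\omega_2''+O(1)$, the quotient $\omega_1''/(\omega_1''+\omega_2'')$ also has a limit.

Now take $\xi=1-\varepsilon_j$ with $j\equiv i$ large. Then $\omega_1\asymp\omega_2\asymp z+1\asymp\varepsilon_j$, and
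\[
\omega_i''\ge c\beta_j/\varepsilon_j,\qquad
\omega_{3-i}''\le C\big(\varepsilon_{j-1}^{-1}+\varepsilon_{j+1}^2\varepsilon_j^{-3}\big)=o(\beta_j/\varepsilon_j).
\]
So the quotient tends to $1$ along odd $j$ and to $0$ along even $j$, a contradiction.

Finally, let $p_n=\rho^{-n}\mu^{*n}(e)$. Since $\partial_z\xi$ is bounded, $\sum_nnp_n<\infty$. At $\xi=1-\varepsilon_j$, formula \eqref{eqabel} gives $\sum_n(n+1)^2\mathrm{e}^{-cn\varepsilon_j}p_n\ge c\beta_j/\varepsilon_j$. The terms with $n<\varepsilon_j^{-1/2}$ contribute at most $C\varepsilon_j^{-1/2}=o(\beta_j/\varepsilon_j)$. In the others, $(n+1)\mathrm{e}^{-cn\varepsilon_j}\le C/\varepsilon_j$. Hence $\sum_{n\ge\varepsilon_j^{-1/2}}np_n\ge c\beta_j$ for large $j$. By the choice of $\varepsilon_j$, we get $\sum_nw(n)\,np_n\ge cj$ for all large $j$.
\end{proof}

The measure in Theorem~\ref{thmsharp} has infinite support, and we do not claim that the weight in \eqref{eqdiv} is optimal for coverings. The example also suggests why exceptional three-manifolds escape our method. Their fundamental groups have amenable free factors of exponential growth, and two such factors may compete as $\Gamma_1$ and $\Gamma_2$ do above.

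\begin{question}
Does Davies' conjecture hold on the universal covering of a connected sum of two Sol manifolds, for every Riemannian metric?
\end{question}

\end{document}
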